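\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hY}{\hat{\mathcal{Y}}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Uloc}{\mathcal{U}_{\mathrm{loc}}}
\newcommand{\Mot}{\mathrm{Mot}^{\mathrm{loc}}}
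\newcommand{\rf}{\mathrm{ref}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\flim}{\text{``}\varinjlim\text{''}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nuc}{Nuc}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Calk}{Calk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}

\title[Degeneration for large categories]
{Hodge-to-de Rham degeneration for large categories over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the noncommutative Hodge-to-de Rham spectral sequence degenerates for every smooth and proper dualizable category over the nuclear modules on a complete discretely valued field of mixed characteristic. This extends Kaledin's degeneration theorem to $p$-adic analytic geometry, and gives a noncommutative form of Scholze's theorem on proper smooth rigid varieties. The category is not required to have compact generators or an integral model. More generally, the result holds for all dualizable localizing motives. The main tool is Efimov's extension of localizing invariants to dualizable categories.
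\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hodge-to-de Rham spectral sequence of a smooth proper variety in characteristic zero degenerates. This classical fact has been extended in two directions. Kaledin \cite{Kal08,Kal17} proved it for small smooth and proper dg categories, as conjectured by Kontsevich and Soibelman \cite{KS09}. Scholze \cite[Corollary 1.8]{Sch13} proved it for proper smooth rigid analytic varieties over a discretely valued $p$-adic field $K.$ His theorem needs no K\"ahler hypothesis, although the same statement for compact complex manifolds is false. Neither of the two theorems contains the other.

In this paper we prove the degeneration for spaces which are both noncommutative and analytic. Such a space is a ``large'' category: a dualizable module $\cC$ over the category $\Nuc(K)$ of nuclear modules \cite{CS,E25a}. It is called smooth and proper if its evaluation and coevaluation over $\Nuc(K)$ have continuous right adjoints. The basic examples are the categories of nuclear sheaves on proper smooth rigid varieties. In general these do not come from small dg categories, see \cite{Mon26}. The Hochschild homology of a smooth and proper $\cC$ relative to $\Nuc(K)$ is a perfect complex $\HH(\cC/K)$ over $K$ with a circle action, and we put $\HP(\cC/K)=\HH(\cC/K)^{tS^1}.$

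\begin{theo}\label{th:main}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p),$ and let $\cC$ be a smooth and proper dualizable category over $\Nuc(K).$ Then the circle action on $\HH(\cC/K)$ is trivial. Equivalently, the spectral sequence
$$\HH_*(\cC/K)[t^{\pm1}]\Longrightarrow\HP_*(\cC/K)$$
degenerates. The same holds for every dualizable object of the category $\Mot_{\Nuc(K)}$ of localizing motives.
\end{theo}

The theorem passes to all fibers of a family, including the fibers over fields such as $\mathbb C_p.$

\begin{cor}\label{cor:families}
Let $A$ be an affinoid $K$-algebra and let $\cC$ be a smooth and proper dualizable category over $\Nuc(A).$ For every homomorphism from $A$ to a field $L,$ the circle action on $\HH(\cC/A)\otimes_A L$ is trivial.
\end{cor}

We make no claim about categories over $\mathbb C_p$ which do not occur in such a family, or about non-archimedean fields of residue characteristic zero.

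The closest earlier results concern base rings without a topology. Mathew \cite{Mat20} deduced Kaledin's theorem and its relative version from the cyclotomic Frobenius. Ramzi \cite{Ram26} observed that this proof applies to all dualizable motives over a connective rational $\bE_\infty$-ring. These arguments descend to a finitely generated base and reduce modulo a large prime. Over $\Nuc(K)$ there is no such descent, and the prime is fixed. Noncommutative $p$-adic Hodge theory at a fixed prime has been developed by Matsumoto \cite{Mats23} for small categories which are smooth and proper over $\cO_K.$ To our knowledge, the degeneration problem over $\Nuc(K)$ has been open.

Our starting point is the main construction of Efimov \cite{E24}. He replaces an object $x$ of a dualizable category by a canonical ind-object $\hY(x),$ and in this way extends every localizing invariant from small categories to dualizable ones. In particular, $\cC$ has a motive $M$ and a cyclotomic spectrum $\THH^{\cont}(\cC).$ The latter is rational, so its Frobenius is zero. However, by \cite{E25b} the category of motives over $\Nuc(\cO_K)$ is again dualizable. Hence we can form $\hY(M),$ and this ind-system of integral motives serves as a model of $\cC.$ Evaluating an invariant on $\hY(M)$ gives its \emph{refined} version. Refined invariants, and the idea of using them to obtain $p$-adic cohomology of a generic fiber, are due to Efimov and Scholze. See \cite{E25b} and the computations of Meyer and Wagner \cite{MW24}, where the tower $(\Z/p^j)_j$ plays the same role as in Section \ref{sec:generic} below.

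We refine $\TC^-(-/\bS[z]).$ Its coefficient ring in degree zero is $W(k)[[z]],$ which we view as functions on the open unit disc. Let $E$ be the Eisenstein polynomial of a uniformizer, and let $E_r=\varphi^r(E).$ The zeros of $E_r$ tend to the boundary of the disc. The proof has three steps.

\begin{itemize}
\item A non-zero differential in the spectral sequence produces a torsion class of refined $\TC^-$ supported at $E=0.$
\item The Frobenius moves such a class from $E_r=0$ to $E_{r+1}=0.$ The pairing with the dual motive shows that it stays non-zero.
\item Near the boundary, refined $\TC^-$ is computed by a finitely generated module over a noetherian ring. Such a module has torsion at only finitely many of these points.
\end{itemize}

For Breuil--Kisin modules this pattern of argument is familiar \cite[Proposition 4.3]{BMS18}. The difficulty here is finiteness. The Hochschild homology of the terms of $\hY(M)$ need not be bounded in either direction. Moreover, the Frobenius lands in a completed localization of $\TC^-,$ from which classes cannot be lifted in general. The key point is Proposition \ref{prop:finite_rank}: modulo $(p,z),$ a compact morphism of motives acts on $\TC^-$ by a map of finite rank. Its proof adapts to trace-class morphisms the duality argument of \cite{AMN18,Mat20}.

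Section \ref{sec:prelim} fixes the notation and states the results on dualizable categories that we use. In Section \ref{sec:generic} we approximate a dualizable motive of the generic fiber by a single integral motive with an idempotent. Section \ref{sec:finiteness} contains two finiteness lemmas. In Section \ref{sec:cyclotomic} we study the cyclotomic invariants of integral motives, and in Section \ref{sec:refined} their refinements. Theorem \ref{th:main} and Corollary \ref{cor:families} are proved in Section \ref{sec:proof}.

\section{Dualizable categories and motives}\label{sec:prelim}

\subsection{Conventions}

Categories are $\infty$-categories, functors between stable categories are exact, and ``continuous'' means colimit-preserving. A continuous functor is strongly continuous if its right adjoint is continuous. We write $\flim$ for formal filtered colimits and $\cY$ for the Yoneda embedding into ind-objects.

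For a module $Y$ over an $\bE_\infty$-ring $\Lambda$ and a homogeneous $a\in\pi_*\Lambda,$ we denote by $Y/a$ the cone of $a.$ When we say that $a$ acts on $Y$ by zero or nilpotently, we refer to the map of modules, and not only to homotopy groups. If $\pi_*\Lambda$ is even and $a$ is a non-zero-divisor, then $a$ acts by zero on $\Lambda/a,$ because the obstruction lies in an odd homotopy group of $\Lambda/a.$ Hence it acts by zero on every $Y/a.$

\subsection{Continuous and refined invariants}

We recall some results of \cite{E24}. For a dualizable stable category $\cC,$ the colimit functor $\Ind(\cC)\to\cC$ has a left adjoint $\hY,$ with values in $\Ind(\cC^{\omega_1}).$ Strongly continuous functors commute with $\hY.$ A morphism $x\to y$ is \emph{compact} if $\cY(x)\to\cY(y)$ factors through $\hY(y).$ If $\hY(x)=\flim\, x_a,$ then for each $a$ some transition map $x_a\to x_b$ is compact. There is a functorial short exact sequence
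\begin{equation}\label{eq:calkin}
0\to\cC\xrightarrow{\hY}\Ind(\cC^{\omega_1})\to\Ind(\Calk^{\cont}_{\omega_1}(\cC))\to0.
\end{equation}
It gives a unique extension $\Phi^{\cont}$ of each finitary localizing invariant $\Phi$ to dualizable categories. The extension is finitary, and it is symmetric monoidal if $\Phi$ is. We also need the following form of the theorem of Neeman and Thomason.

\begin{prop}[\cite{E24}]\label{prop:NT}
Let $\cC$ be dualizable and let $\cA\subset\cC^\omega$ be a stable subcategory. If $x$ is a compact object of $\cC/\Ind(\cA),$ then $x\oplus x[1]$ is the image of a compact object of $\cC.$
\end{prop}

Now let $\cC$ be a rigid symmetric monoidal category \cite{Ram24,E25a}. Then $\cC$ is dualizable, its compact objects are the dualizable ones, and $\hY$ is symmetric monoidal. Every compact morphism $f:x\to y$ is \emph{trace-class}: there are an object $n$ and maps $\eta:\one\to n\otimes y$ and $\mathrm{ev}:x\otimes n\to\one$ such that $f=(\mathrm{ev}\otimes y)\circ(x\otimes\eta).$ A continuous symmetric monoidal functor between rigid categories is strongly continuous.

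\begin{defi}
Let $\cC$ be rigid and let $G:\cC\to\cD$ be an exact functor to a cocomplete stable category. Its refinement is the continuous functor
$$G^{\rf}(x)=\varinjlim G(x_a),\qquad\text{where }\hY(x)=\flim\, x_a.$$
\end{defi}

The natural map $G^{\rf}\to G$ is an equivalence on compact objects, and on all objects if $G$ is continuous. For a compact $f:x\to y,$ the map $G(f)$ factors through $G^{\rf}(y).$ Refinement preserves symmetric monoidal and lax symmetric monoidal structures, and monoidal transformations.

\subsection{Nuclear modules}

Let $A_0$ be a $p$-complete noetherian ring without $p$-torsion. We denote by $\Nuc(A_0)$ either the category of Clausen and Scholze \cite{CS} or its enlargement studied in \cite{E25a}. Only the following properties are used, and they hold for both versions.

\begin{itemize}
\item[(N1)] The category $\Nuc(A_0)$ is rigid and functorial in $A_0.$ There is a fully faithful continuous symmetric monoidal functor $D(A_0)\to\Nuc(A_0),$ which identifies $\Perf(A_0)$ with the compact objects.
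\item[(N2)] This functor is an equivalence on the subcategories of $p$-power torsion objects.
\end{itemize}

For $A=A_0[1/p],$ the category $\Nuc(A)$ is obtained by inverting $p.$ By (N2) and Proposition \ref{prop:NT} we have $\Nuc(A)^\omega\simeq\Perf(A).$

For a rigid category $\cE,$ let $\Uloc:\mathrm{Cat}^{\mathrm{dual}}_{\cE}\to\Mot_{\cE}$ be the universal finitary localizing invariant of dualizable $\cE$-modules and strongly continuous $\cE$-linear functors. It is symmetric monoidal, and universal as such. Smooth and proper categories over $\cE$ are the dualizable objects of its source.

\begin{theo}[{\cite[Theorem 0.3]{E25b}}]
If $\cE$ is rigid, then so is $\Mot_{\cE}.$
\end{theo}

\subsection{Hochschild homology}

Suppose that $\cC$ is generated over $\cE$ by compact objects. Then $\HH(\cC/\cE)$ is the cyclic bar construction of the $\cE$-enriched category $\cC^\omega.$ The relative form of \eqref{eq:calkin} resolves any dualizable $\cE$-module by such categories \cite{E25a,E25b}. We obtain a continuous symmetric monoidal functor
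$$\HH(-/\cE):\Mot_{\cE}\to\Fun(BS^1,\cE),$$
compatible with base change in $\cE.$ The underlying object of $\HH(\cC/\cE)$ is the trace of the identity functor, cf.\ \cite{HSS17}. In particular, a dualizable motive $M$ over $\Nuc(A)$ gives a perfect $A$-module with a circle action. We denote it by $\HH(M/A).$

\begin{lemma}\label{lem:transfer}
Let $V$ be a perfect complex over a field $K$ with a non-trivial circle action. Then the composite $V_{hS^1}[1]\to V^{hS^1}\to V$ of the norm and the forgetful map is non-zero on some homotopy group.
\end{lemma}

\begin{proof}
The graded $K[t]$-module $\pi_*V^{hS^1},$ where $|t|=-2,$ is finitely generated, and $V\simeq V^{hS^1}/t.$ If this module is free, then a basis gives an equivariant equivalence to $V$ from a complex with trivial action. Otherwise it contains a $t$-power torsion element which is not divisible by $t.$ This element vanishes in $V^{tS^1},$ so it is a norm, and its image in $\pi_*V$ is non-zero.
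\end{proof}

\section{Motives of the generic fiber}\label{sec:generic}

Until Section \ref{sec:proof} we assume that the residue field $k$ of $\cO=\cO_K$ is perfect. We put
$$\cE=\Nuc(\cO),\quad\cM=\Mot_{\cE},\quad U=\Uloc(\Nuc(K)),\quad B_j=\Uloc(\cE\otimes_{D(\Z)}D(\Z/p^j)).$$
Both $U$ and $B_j$ are commutative algebras in $\cM,$ and $U$ is idempotent. By (N2), $B_j$ is the motive of $D(\cO/p^j).$ Restriction of scalars is a symmetric monoidal functor $\Mot_{\Nuc(K)}\to\Mod_U(\cM),$ compatible with Hochschild homology. We will therefore work with dualizable $U$-modules.

Fix a sufficiently large regular cardinal $\kappa.$ Let $\cJ_j\subset\cM^\kappa$ be the thick subcategory generated by the objects $B_j\otimes X$ with $X\in\cM^\kappa.$ It is a tensor ideal, and it contains the $B_j$-modules which lie in $\cM^\kappa.$ We have $\cJ_j\subset\cJ_{j+1},$ and we put $\cJ=\bigcup_j\cJ_j.$

\begin{prop}\label{prop:approx}
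Let $M$ be a dualizable $U$-module. There exist a compact morphism $f:M_0\to M_1$ in $\cM^\kappa,$ an integer $j,$ and a morphism $h:M_1\to M_0$ in $\cM^\kappa/\cJ_j,$ such that $e=hf$ is idempotent up to homotopy and the following holds. If $G$ is an exact functor from $\cM$ to a cocomplete stable category which vanishes on $\cJ,$ then

1) the map $G(\one)\to G^{\rf}(U)$ is an equivalence;

2) the object $G^{\rf}(M)$ is the image of $e$ acting on $G(M_0),$ naturally in $G.$
\end{prop}

\begin{proof}
Let $q:\Ind(\cM^\kappa)\to\Ind(\cM^\kappa/\cJ)$ be the quotient functor. It is symmetric monoidal, and $G^{\rf}$ factors through $q\hY.$ The fiber $I$ of $\one\to U$ is the motive of $\cE\otimes_{D(\Z)}D_{p\text{-}\tors}(\Z).$ The compact objects of $D_{p\text{-}\tors}(\Z)$ form the bounded derived category of finite abelian $p$-groups, which is $\varinjlim_j D^b_{\mathrm{coh}}(\Z/p^j).$ Hence $I=\varinjlim_j I_j,$ where $I_j$ is a $B_j$-module. As $\kappa$ is large, we have $I_j\in\cJ.$

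The map $\hY(I)\to\hY(\one)=\cY(\one)$ factors through $\flim\, I_j,$ so $q\hY(I)\to\one$ is zero. On the other hand, $I\otimes U=0,$ so this map becomes an equivalence after tensoring with $q\hY(I).$ Therefore $q\hY(I)=0,$ which gives 1).

Since $q\hY(U)=\one,$ the object $q\hY(M)$ is dualizable, hence compact. Write $\hY(M)=\flim\, M_a.$ For some term $M_0$ of this system, the map $q(M_0)\to q\hY(M)$ has a section $s.$ Choose a compact transition map $f:M_0\to M_1,$ and let $h$ be the composite of $q(M_1)\to q\hY(M)$ with $s.$ Then $hf$ is an idempotent with image $q\hY(M),$ which gives 2). Finally, $\cM^\kappa/\cJ$ is the filtered colimit of the categories $\cM^\kappa/\cJ_j.$ Hence $h$ and the relation $e^2=e$ lift to some finite stage.
\end{proof}

\begin{cor}\label{cor:isogeny}
Keep this notation. Let $\Lambda$ be an $\bE_\infty$-ring, let $a\in\pi_0\Lambda,$ and let $G:\cM\to\Mod(\Lambda)$ be an exact functor such that $a$ acts nilpotently on $G(X)$ for all $X\in\cJ_j.$ Then there are an integer $c\geq1$ and an endomorphism $g$ of $G(M_0)$ such that $g$ factors through $G(f),$ we have $g^2=a^cg,$ and $g$ induces $a^ce$ after inverting $a.$
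\end{cor}

\begin{proof}
Invert $a$ in the groups of morphisms of the homotopy category of $\Mod(\Lambda).$ A map whose cone is killed by a power of $a$ becomes invertible. Hence $G$ gives a functor from the homotopy category of $\cM^\kappa/\cJ_j$ to this category. In $\pi_0\End(G(M_0))[1/a]$ we can therefore write $e=a^{-c}g,$ where $g$ factors through $G(f).$ The element $g^2-a^cg$ is killed by a power of $a.$ It remains to replace $(g,c)$ by $(a^ng,c+n)$ for a large $n.$
\end{proof}

\section{Two finiteness lemmas}\label{sec:finiteness}

Both lemmas are variants of the principle, used by Cartan--Serre and by Kiehl, that a compact projector has finite rank.

\begin{lemma}\label{lem:fredholm}
Let $\Lambda$ be a $p$-complete $\bE_\infty$-ring with the following property:

$(*)$ a $p$-complete $\Lambda$-module $Y$ is perfect whenever $Y/p$ is perfect.

\noindent Let $X$ be a $p$-complete module with an endomorphism $g$ such that $g^2=p^cg,$ $c\geq1.$ Suppose that for each $n$ the induced endomorphism of $X/p^n$ factors through a perfect module. Then the ind-object
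$$x=\flim\,(X\xrightarrow{g}X\xrightarrow{g}\cdots)$$
lies in the thick subcategory generated by $\cY(\Lambda)[1/p].$
\end{lemma}

\begin{proof}
Let $\cW$ be a small thick subcategory of $p$-complete modules containing $\Lambda$ and $X.$ Let $\cA\subset\cW$ consist of the perfect modules on which $p$ is nilpotent. We identify $\Ind(\cW)/\Ind(\cA)$ with the right orthogonal $\cA^\perp,$ which is closed under colimits. The relation $g^2=p^cg$ implies that $p$ is invertible on $x$ and that $x$ is a retract of $\cY(X)[1/p].$ In particular $x\in\cA^\perp.$

We claim that $x$ is compact in $\cA^\perp.$ Take $w\in\cA^\perp,$ and let $w'=\varinjlim_n w/p^n$ be the cone of $w\to w[1/p].$ The endomorphism $g$ of $X/p^n$ factors through an object of $\cA,$ because a map $Q\to X/p^n$ extends to $Q/p^{2n}.$ Hence $g$ acts by zero on the homotopy groups of
$$\Hom(X,w/p^n)\simeq\Hom((X/p^n)[-1],w),$$
and so on those of $\Hom(X,w').$ The Milnor sequence gives $\Hom(x,w')=0.$ Thus $\Hom(x,w)\simeq\Hom(x,w[1/p]).$ This is a natural retract of $\Hom(X,w[1/p]),$ which commutes with colimits in $w.$ The claim follows.

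By Proposition \ref{prop:NT}, the object $x\oplus x[1]$ is the image of some $Y\in\cW.$ The image of $Y/p$ is zero, so $Y/p\in\cA,$ and $Y$ is perfect by $(*).$ The fiber of $\cY(Y)\to x\oplus x[1]$ lies in $\Ind(\cA),$ hence $x\oplus x[1]\simeq\cY(Y)[1/p].$
\end{proof}

\begin{lemma}\label{lem:nakayama}
Let $A$ be a noetherian ring which is complete with respect to $z\in A.$ Let $Q$ be a derived $z$-complete $A$-module with an endomorphism $g$ such that $g^2=z^cg.$ Suppose that $gQ$ has finitely generated image in $Q/z^{c+1}Q.$ Then $gQ[1/z]$ is finitely generated over $A[1/z].$
\end{lemma}

\begin{proof}
Choose a finitely generated $Q_0\subset gQ$ with $gQ\subset Q_0+z^{c+1}Q.$ Applying $g,$ we see that the module $Q_1=z^cgQ$ satisfies $Q_1=z^cQ_0+zQ_1.$ Derived complete modules are closed under images and cokernels, and they include the finitely generated ones. So $Q_1/z^cQ_0$ is derived complete and $z$-divisible, and therefore zero.
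\end{proof}

\section{Cyclotomic invariants of integral motives}\label{sec:cyclotomic}

\subsection{Continuous topological Hochschild homology}

We use cyclotomic spectra in the sense of \cite{NS18}, with no boundedness condition. Recall that $\THH$ is a symmetric monoidal finitary localizing invariant from small $\cO$-linear categories to cyclotomic $\THH(\cO)$-modules, see \cite[Section 2]{Mat20}. Put $\Lambda_0=\THH(\cO)^\wedge_p$ and $\Gamma=\Hom_{\cE}(\one,-).$

\begin{prop}\label{prop:H}
1) The invariant $\THH^{\cont}$ induces a continuous symmetric monoidal functor from $\cM$ to cyclotomic $\THH(\cO)$-modules, localized at the mod $p$ equivalences.

2) Let $H(X)$ be the $p$-completion of the underlying module of its value on $X\in\cM.$ There is a natural $S^1$-equivariant equivalence
$$(H(X)\otimes_{\Lambda_0}\cO)^\wedge_p\simeq\Gamma(\HH(X/\cE))^\wedge_p.$$
\end{prop}

\begin{proof}
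1) The sequence \eqref{eq:calkin} is $\cO$-linear for an $\cO$-linear category. Hence $\THH^{\cont}$ is symmetric monoidal on dualizable $D(\cO)$-modules. It vanishes modulo $p$ on $K$-linear categories, so modulo $p$ it depends only on the subcategory of $p$-power torsion objects. Restriction of scalars from $\cE$ to $D(\cO)$ is lax symmetric monoidal. By (N2), its structure maps $D(\cO)\to\cE$ and $\cC\otimes_{D(\cO)}\cD\to\cC\otimes_{\cE}\cD$ are equivalences on torsion subcategories. So after the localization the composite is a symmetric monoidal finitary localizing invariant, and it factors through $\cM.$

2) Both sides are localizing invariants. It suffices to identify them naturally on categories $\cC$ which are generated over $\cE$ by compact objects. By (N2), the functor $\Ind(\cC^\omega)\to\cC$ is then an equivalence on torsion subcategories. So the left side is the $p$-completed cyclic bar construction of the $\cO$-linear category $\cC^\omega.$ Again by (N2), the functor $\Gamma(-)^\wedge_p:\cE\to D(\cO)^\wedge_p$ is the $p$-completion of $\cE,$ which is continuous and symmetric monoidal. Hence the right side has the same description.
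\end{proof}

The ring $\Lambda_0$ is connective, and its positive homotopy groups are torsion \cite[Section 4]{KN22}. Thus
\begin{equation}\label{eq:rational}
\Lambda_0[1/p]\simeq K.
\end{equation}
It satisfies the condition $(*)$ of Lemma \ref{lem:fredholm}. Indeed, a $p$-complete module with perfect reduction is bounded below, and for such modules perfectness can be tested modulo $p$ \cite[Section 8.3.5]{Lur18}.

\subsection{The Breuil--Kisin coefficients}

Choose a uniformizer of $\cO,$ with Eisenstein polynomial $E\in W(k)[z]$ of degree $\nu.$ Put $\fS=W(k)[[z]],$ with the Frobenius $\varphi(z)=z^p,$ and put $E_r=\varphi^r(E).$ Then
\begin{equation}\label{eq:Er}
E_r=z^{\nu p^r}+pu_r,\qquad u_r\in\fS^\times.
\end{equation}
These elements generate distinct prime ideals. In particular, for $r\ne s$ the ideal $(E_r,E_s)$ contains a power of $p$ and a power of $z.$

Put $R=\THH(\cO/\bS[z])^\wedge_p$ and $\Lambda=R^{hS^1}.$ By \cite[Section 11, in particular Proposition 11.10]{BMS19}, the ring $R$ is a cyclotomic $\bE_\infty$-algebra over $\THH(\cO),$ and
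\begin{gather*}
\pi_*R=\cO[\sigma],\qquad\pi_*\Lambda=\fS[\sigma,t]/(\sigma t-E),\qquad|\sigma|=2,\quad|t|=-2,\\
\pi_*R^{tS^1}=\fS[t^{\pm1}],\qquad\pi_*R^{tC_p}=(\fS/E_1)[t^{\pm1}].
\end{gather*}
The canonical map $\Lambda\to R^{tS^1}$ inverts $t.$ The Frobenius $\varphi:\Lambda\to R^{tS^1}$ extends the Frobenius of $\fS,$ and $\varphi(t)$ is a unit multiple of $E_1t.$

The ring $\Lambda$ also satisfies $(*).$ Indeed, suppose that $Y$ is $p$-complete and $Y/p$ is perfect. Then $\pi_*Y$ is finitely generated over $\pi_*\Lambda,$ by the derived Nakayama lemma in each degree. Since $\pi_*\Lambda$ is regular noetherian of finite dimension, $Y$ is perfect.

We define functors on $\cM$ by
\begin{align*}
T(X)&=(H(X)\otimes_{\Lambda_0}R)^\wedge_p,& F(X)&=T(X)^{hS^1},\\
T^t(X)&=(T(X)^{tC_p})^\wedge_p,& P(X)&=T^t(X)^{h(S^1/C_p)}.
\end{align*}
So $T,$ $F$ and $P$ are the versions of $\THH,$ $\TC^-$ and $\TP$ relative to $\bS[z].$ The functor $T$ is symmetric monoidal with values in $p$-complete $R$-modules, and the other three are lax symmetric monoidal. The Frobenius $\varphi:T\to T^t$ is a monoidal transformation, and so are the two maps $\varphi,\can:F\to P.$ We regard $P$ as a $\Lambda$-module via $\can.$

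Choose a complex orientation of the even ring $\Lambda,$ and let $\chi$ be the standard character of $S^1.$ The equivariant map $\Lambda\to R$ gives a $\pi_*\Lambda$-algebra homomorphism
\begin{equation}\label{eq:orientation}
\pi_*\Lambda[[x]]=\pi_*(\Lambda^{BS^1})\to\pi_*\Lambda.
\end{equation}
It sends $x$ and the $p$-series $[p](x)$ to the Euler classes $t_1$ and $t_p$ of $\chi$ and $\chi^p.$

\begin{lemma}\label{lem:coefficients}
Up to units of $\fS$ we have $t_1=t$ and $t_p=E_1t.$ Moreover, the following holds naturally in $X\in\cM.$

1) The module $F(X)$ is $(p,z)$-complete, and $F(X)/t\simeq T(X).$ The fiber of $F(X)\to F(X)[1/t]$ is $T(X)_{hS^1}[1],$ mapping by the norm.

2) The module $T^t(X)$ is the $p$-completion of $(F(X)/t_p)[1/t].$

3) The map $\can$ exhibits $P(X)$ as the $(p,z)$-completion of $F(X)[1/t].$
\end{lemma}

\begin{proof}
These formulas are standard; we check that they need no boundedness. Let $Y$ be any equivariant $R$-module. The cofiber sequences $S(V)_+\to S^0\to S^V$ and the Thom isomorphisms give $Y^{hS^1}/t_1\simeq Y$ and $Y^{hS^1}/t_p\simeq Y^{hC_p}.$ The spheres $S(\chi^{\oplus n})$ are finite free complexes with colimit $ES^1.$ It follows that $Y^{hS^1}$ is $t_1$-complete, and that
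$$Y^{tS^1}\simeq Y^{hS^1}[1/t_1],\qquad Y^{tC_p}\simeq Y^{hC_p}[1/t_1].$$
Taking $Y=R$ identifies $t_1$ and $t_p.$ Taking $Y=T(X)$ gives 1) and 2), since $z^\nu\in(p,t).$

The same argument for the group $S^1/C_p$ shows that $P(X)$ is $t_p$-complete and $P(X)/t_p\simeq T^t(X).$ Since $t$ is invertible in $P(\one),$ we get a map $F(X)[1/t]\to P(X).$ Its target is $(p,E_1)$-complete, and by 2) it is an equivalence modulo $(p,E_1).$ The radical of this ideal is $(p,z),$ so 3) follows.
\end{proof}

\subsection{The algebras $B_j$}

We show that $F(B_j)$ is supported away from the points $E_r=0,$ $r\geq1,$ and away from the boundary of the disc.

\begin{prop}\label{prop:torsion}
Put $D_j=\pi_0F(B_j).$

1) We have $p^j\in E_rD_j$ for all $r\geq1.$

2) Some power of $z$ lies in $pD_j.$
\end{prop}

\begin{proof}
1) The ring $T(B_j)=\THH((\cO/p^j)/\bS[z])^\wedge_p$ is connective. By Lemma \ref{lem:coefficients}, the fiber of $\can:F(B_j)\to P(B_j)$ is the completion of a $1$-connective module, so it is $1$-connective. Hence $\can$ is bijective on $\pi_0,$ and $\psi=\can^{-1}\varphi$ is a ring endomorphism of $D_j$ extending the Frobenius of $\fS.$ Since $p^j=0$ in $\pi_0T(B_j),$ the element $p^j$ is divisible by $t$ in $\pi_*F(B_j).$ Applying $\varphi$ gives $p^j\in E_1D_j.$ Now apply $\psi^{r-1}.$

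2) Let $v_1\in\pi_{2p-2}\Lambda$ be the coefficient of $x^p$ in $[p](x).$ We claim that $p$ does not divide $v_1.$ Otherwise $[p](x)\in(p,x^{p^2}),$ and \eqref{eq:orientation} gives $t_p\in(p,t^{p^2}).$ In degree $-2$ this says that $E_1\in(p,E^{p^2-1})$ in $\fS.$ This contradicts \eqref{eq:Er}, because $p<p^2-1.$ Consequently the image of $v_1t^{p-1}$ in $\fS/p=k[[z]]$ is non-zero, so it is a unit multiple of a power of $z.$

By \cite[Theorem 1.1]{BCM20}, the spectrum $K(\Z/p^j)$ is $K(1)$-acyclic. The trace makes $F(B_j)$ an algebra over it, hence $(F(B_j)/p)[v_1^{-1}]=0.$ So a power of $v_1$ is divisible by $p$ in $\pi_*F(B_j),$ and the same follows for a power of $z.$
\end{proof}

\subsection{Compact morphisms have finite rank}

Let $X\to X'$ be a trace-class map of $p$-complete modules over an $\bE_\infty$-ring. The completed and the ordinary tensor products agree modulo $p^n.$ Therefore $X/p^n\to X'/p^n$ is trace-class among all modules, and so it factors through a perfect module. This applies to $H(f)$ and $T(f)$ when $f$ is a compact morphism in $\cM.$

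For $F(f)$ the same reasoning works only modulo powers of $(p,t).$ The Frobenius lets us drop the reduction modulo $t.$

\begin{prop}\label{prop:finite_rank}
Let $V$ be a perfect $\Lambda$-module on which $p$ and $z$ act nilpotently. For every compact morphism $f:X\to X'$ in $\cM,$ the map $V\otimes_\Lambda F(f)$ factors through a perfect $\Lambda$-module.
\end{prop}

\begin{proof}
Unmarked tensor products of modules are over $\Lambda.$ Consider the functor to the ind-completion of the Calkin category
$$G_V:\cM\to\Ind(\Mod(\Lambda)/\Perf(\Lambda)),\qquad G_V(X)=\cY(V\otimes F(X)).$$
The assertion for $V$ says that $G_V$ kills compact morphisms, or equivalently that $G_V^{\rf}=0.$ The modules $V$ with this property form a thick subcategory. Any $V$ as in the statement is a retract of $V\otimes\Lambda/(p^n,t_p^n)$ for some $n.$ We may therefore assume that $V=\Lambda/(p,t_p).$

We have $G_V^{\rf}/t=0,$ since $T(f)/p$ factors through a perfect $R$-module and $R=\Lambda/t$ is perfect over $\Lambda.$ It remains to show that $G_V^{\rf}[1/t]=0.$ This follows from the next claim.

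\medskip\noindent{\bf Claim.} {\it For a compact $f,$ there is an integer $c$ such that $t^c(V\otimes F(f))$ factors through a perfect module.}\medskip

Choose $\eta:\one\to N\otimes X'$ and $\mathrm{ev}:X\otimes N\to\one$ which exhibit $f$ as trace-class. Put $[\eta]=F(\eta)(1)\in\pi_0F(N\otimes X').$ By Lemma \ref{lem:coefficients} we have $T^t(-)/p\simeq V\otimes F(-)[1/t].$ The transformations $F\to T^t$ and $\varphi:T\to T^t$ are natural and unital. Hence the image of $[\eta]$ in $\pi_0T^t(N\otimes X')$ is equal to
$$T^t(\eta)(1)=\varphi(T(\eta)(1)).$$
Now $T(N\otimes X')/p\simeq(T(N)\otimes_RT(X'))/p,$ and $\varphi$ is monoidal. So modulo $p$ this class comes from the uncompleted tensor product
$$(T^t(N)\otimes_{T^t(\one)}T^t(X'))/p\simeq V\otimes F(N)\otimes F(X')[1/t].$$
Clear the denominators, and write $F(X')$ as a filtered colimit of perfect modules. We find an integer $c$ and a perfect module $Q$ with a map $Q\to F(X'),$ such that the image of $t^c[\eta]$ in $\pi_*(V\otimes F(N\otimes X'))$ comes from a class $\zeta\in\pi_*(V\otimes F(N)\otimes Q).$

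Let $\iota:\Lambda\to V$ be the unit. By associativity of the lax monoidal structure, $t^c(\iota\otimes F(f))$ is, up to a shift, the composite
$$F(X)\xrightarrow{\zeta}V\otimes F(X)\otimes F(N)\otimes Q\xrightarrow{\mathrm{ev}}V\otimes Q\to V\otimes F(X').$$
Finally, $p$ and $t_p$ act by zero on $V,$ so $V\otimes\iota:V\to V\otimes V$ has a retraction. Tensor the above composite with $V$ and apply this retraction. This factors $t^c(V\otimes F(f))$ through the perfect module $V\otimes V\otimes Q.$
\end{proof}

\section{Refined invariants of a dualizable motive}\label{sec:refined}

In this section $M$ is a dualizable $U$-module with dual $M^\vee.$ We fix $M_0,$ $f,$ $j$ and $e$ as in Proposition \ref{prop:approx}. Bold letters denote refinements with $p$ inverted:
$$\bH=H^{\rf}[1/p],\quad\bT=T^{\rf}[1/p],\quad\bF=F^{\rf}[1/p],\quad\bP=P^{\rf}[1/p].$$
Here the colimits are taken in spectra, without completion. These functors are lax symmetric monoidal. Hence the evaluation $M\otimes M^\vee\to U$ gives pairings, which we denote by $\langle-,-\rangle.$

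\subsection{Comparison with Hochschild homology}

\begin{prop}\label{prop:hodge}
1) We have $\bH(U)\simeq K,$ and the pairing between $\pi_*\bH(M)$ and $\pi_*\bH(M^\vee)$ is a perfect pairing of finite-dimensional graded vector spaces.

2) There is an $S^1$-equivariant equivalence $\bH(M)\simeq\HH(M/K).$
\end{prop}

\begin{proof}
1) Let $G(X)=\cY(H(X))[1/p].$ This is a symmetric monoidal functor to the category of those ind-objects of $p$-complete $\Lambda_0$-modules on which $p$ is invertible. It vanishes on $\cJ,$ because $p^n=0$ in $\pi_0H(B_n).$ By Proposition \ref{prop:approx} the object $G^{\rf}(U)$ is the unit, so $G^{\rf}(M)$ and $G^{\rf}(M^\vee)$ are dual to each other.

Take the endomorphism $g$ of $H(M_0)$ from Corollary \ref{cor:isogeny}, with $a=p.$ Then $G^{\rf}(M)$ is the formal colimit along $g.$ Since $g$ factors through $H(f),$ Lemma \ref{lem:fredholm} shows that $G^{\rf}(M)$ lies in the thick subcategory generated by the unit. By \eqref{eq:rational} the endomorphism ring of the unit is the field $K.$ Hence $G^{\rf}(M)$ is a finite direct sum of shifts of the unit. Taking the colimit in spectra gives 1).

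2) By \eqref{eq:rational}, the transformation $Y\to(Y\otimes_{\Lambda_0}\cO)^\wedge_p$ is a rational equivalence for $Y=\Lambda_0.$ Extend it to ind-objects by colimits and evaluate it on $G^{\rf}(M).$ Using Proposition \ref{prop:H}, we obtain an equivariant equivalence
$$\bH(M)\simeq(\Gamma^\wedge_p\circ\HH(-/\cE))^{\rf}(M)[1/p].$$
There is a natural equivariant map from $\HH(M/K)=(\Gamma\circ\HH(-/\cE))^{\rf}(M)$ to the right side. We check that it is an equivalence of underlying spectra. The functor $\HH(-/\cE):\cM\to\cE$ is strongly continuous, so it commutes with $\hY.$ Thus our map is the value on $\HH(M/\cE)$ of the transformation
$$\Gamma[1/p]\to(\Gamma^\wedge_p)^{\rf}[1/p]$$
of continuous functors on $\cE.$ This transformation is an equivalence on the unit, because $\cO$ is $p$-complete. Hence it is an equivalence on $D(\cO),$ which contains $\HH(M/\cE)\in\Perf(K).$
\end{proof}

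\subsection{The points $E_r=0$}

\begin{prop}\label{prop:can}
Let $r\geq1$ and $m\geq1.$

1) The functor $(F/E_r^m)[1/p]$ vanishes on $\cJ,$ and $\pi_0(\bF(U)/E_r)\cong\fS[1/p]/E_r.$

2) The map $\can:\bF(M)/E_r^m\to\bP(M)/E_r^m$ is an equivalence.
\end{prop}

\begin{proof}
We may assume that $m=1.$ By Proposition \ref{prop:torsion}, $p$ acts nilpotently on $F(B_n\otimes X)/E_r$ for all $n$ and $X.$ Hence it acts nilpotently on $F(X)/E_r$ for $X\in\cJ.$ Together with Proposition \ref{prop:approx} this gives 1).

Apply Corollary \ref{cor:isogeny} to $F/E_r$ and $a=p.$ The resulting endomorphism $g$ satisfies the hypotheses of Lemma \ref{lem:fredholm}, by Proposition \ref{prop:finite_rank} for $V=\Lambda/(E_r,p^n).$ So the ind-object
$$x=(\cY(F/E_r)[1/p])^{\rf}(M)$$
lies in the thick subcategory generated by $\cY(\Lambda)[1/p].$ The module $\Lambda[1/t]$ is $p$-complete, since each of its non-zero homotopy groups is $\fS.$ Therefore the transformation $Y[1/t]\to Y[1/t]^\wedge_p,$ extended to ind-objects by colimits, is an equivalence on $x.$

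By Lemma \ref{lem:coefficients} and \eqref{eq:Er}, we have $P(X)/E_r\simeq(F(X)/E_r)[1/t]^\wedge_p.$ We conclude that $\bP(M)/E_r\simeq(\bF(M)/E_r)[1/t].$ But $t$ is already invertible on $\bF(M)/E_r,$ because $\sigma t=E$ is a unit in $\fS[1/p]/E_r.$
\end{proof}

\subsection{The boundary of the disc}

\begin{prop}\label{prop:boundary}
Fix $i\in\Z.$ For all sufficiently large $r,$ every $E_r$-power torsion element of $\pi_i\bF(M)$ is divisible by $E_r.$
\end{prop}

\begin{proof}
By Proposition \ref{prop:torsion} we can write $z^b=py$ with $y\in D_j.$ Choose $N>b.$ Let $\Lambda[\varepsilon]=\Lambda\otimes\bS[\mathbb N],$ with $\varepsilon$ of degree zero, and put
$$L=\Lambda[\varepsilon]/(p-z^N\varepsilon),\qquad G(X)=(L\otimes_\Lambda F(X))^\wedge_z.$$
Informally, $G$ is the restriction of $F$ to the annulus $|p|\leq|z|^N<1.$ We use $L$ only as a $\Lambda[\varepsilon]$-module. The homotopy groups of $G(X)$ are derived $z$-complete modules over the noetherian ring $A=\fS[\varepsilon]^\wedge_z.$

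\medskip\noindent{\bf Step 1.} {\it The element $z$ acts nilpotently on $G(X)$ for $X\in\cJ_j.$}

It suffices to treat the objects $B_j\otimes X.$ On $G(B_j\otimes X)$ the element
$$y(p-z^N\varepsilon)=z^b(1-z^{N-b}\varepsilon y)$$
acts by zero. The second factor acts invertibly, by $z$-completeness.

In particular, $e$ acts on $\pi_iG(M_0)[1/z].$ Denote its image by $Q_M.$

\medskip\noindent{\bf Step 2.} {\it For large $r,$ the module $Q_M$ has no $E_r$-torsion.}

Take $g$ and $c$ from Corollary \ref{cor:isogeny} for $G$ and $a=z.$ Both $p$ and $z$ act nilpotently on $L'=L/z^{c+1}.$ So $L'$ is a retract of $L'\otimes_\Lambda\Lambda/(p^n,z^n)$ for large $n.$ By Proposition \ref{prop:finite_rank}, the map $G(f)/z^{c+1}=L'\otimes_\Lambda F(f)$ factors through a perfect $\Lambda[\varepsilon]$-module. Hence so does $g$ modulo $z^{c+1}.$

Each homotopy group of a perfect $\Lambda[\varepsilon]$-module is finitely generated over $\fS[\varepsilon].$ For $Q=\pi_iG(M_0)$ we have $Q/z^{c+1}Q\subset\pi_i(G(M_0)/z^{c+1}).$ Hence Lemma \ref{lem:nakayama} applies, and $Q_M=gQ[1/z]$ is finitely generated over $A[1/z].$ It has finitely many associated primes. Each of them contains at most one $E_r,$ because $(E_r,E_s)$ contains a power of $z$ for $r\ne s.$

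\medskip\noindent{\bf Step 3.} {\it If $\nu p^r\geq N,$ then for all $m$ the natural map $F\to G$ induces equivalences}
$$(F/E_r^m)[1/p]\simeq(F/E_r^m)[1/z]\simeq(G/E_r^m)[1/z].$$

We may assume that $m=1.$ The first equivalence follows from \eqref{eq:Er}. Put $w=-u_r^{-1}z^{\nu p^r-N}\in\fS.$ On $\Lambda[\varepsilon]/E_r$ the map $p-z^N\varepsilon$ is homotopic to $(w-\varepsilon)z^N.$ This gives a cofiber sequence
$$\Lambda[\varepsilon]/(E_r,z^N)\to L/E_r\to\Lambda[\varepsilon]/(E_r,w-\varepsilon).$$
The composite of the second map with $\Lambda/E_r\to L/E_r$ is an equivalence. So $z$ acts nilpotently on the cone of $\Lambda/E_r\to L/E_r.$ This property is preserved by tensoring with $F(X)$ and by completion. Since $F(X)$ is $z$-complete, the second equivalence follows.

\medskip
Now take $r\geq1$ as in Steps 2 and 3, and consider the Bockstein transformation $\partial:F/E_r^m\to F[1]\to(F/E_r)[1].$ By Propositions \ref{prop:approx} and \ref{prop:can}, the map
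\begin{equation}\label{eq:bockstein}
\partial:\pi_{i+1}(\bF(M)/E_r^m)\to\pi_i(\bF(M)/E_r)
\end{equation}
is obtained by evaluating $\partial[1/p]$ on $M_0$ and passing to the images of $e.$ By Step 3 we may replace $F[1/p]$ here by $G[1/z].$ The latter functor is defined on $\cM^\kappa/\cJ_j,$ so its boundary maps commute with $e.$ Thus \eqref{eq:bockstein} factors through the $E_r^m$-torsion of $Q_M,$ and it is zero by Step 2.

An element $\tau\in\pi_i\bF(M)$ killed by $E_r^m$ is the boundary of an element of the source of \eqref{eq:bockstein}. Hence $\tau$ vanishes in $\pi_i(\bF(M)/E_r),$ that is, $\tau$ is divisible by $E_r.$
\end{proof}

\section{The degeneration theorem}\label{sec:proof}

\subsection{Categories over a field}

\begin{proof}[Proof of Theorem \ref{th:main}]
It is enough to prove the assertion about motives. The field $K$ embeds continuously into a complete discretely valued field with perfect residue field. Hochschild homology commutes with this base change, and degeneration can be tested after it. So we may assume that $k$ is perfect, and we view the motive as a dualizable $U$-module $M.$

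Let $d\in\pi_*\Lambda$ be homogeneous. A \emph{linked pair at $d$} of degree $i$ consists of classes
$$\tau\in\pi_i\bF(M),\qquad\beta\in\pi_{-i}(\bF(M^\vee)/d)$$
such that $\tau$ is killed by a power of $d,$ and $\langle\tau,\beta\rangle=1$ in $\pi_0(\bF(U)/d).$ Linked pairs for $\bP$ are defined in the same way. Their existence is not affected by multiplying $d$ by a homogeneous unit.

Suppose that the circle action on $\HH(M/K)$ is non-trivial.

\medskip\noindent{\bf Claim 1.} {\it There is a linked pair at $t,$ of some degree $i.$}\medskip

By Lemma \ref{lem:transfer} and Proposition \ref{prop:hodge}, there is a class $\gamma\in\pi_{i-1}(\bH(M)_{hS^1})$ whose norm has non-zero image $\tau_0\in\pi_i\bH(M).$ By the same proposition, there is $\beta_0\in\pi_{-i}\bH(M^\vee)$ with $\langle\tau_0,\beta_0\rangle=1.$ Consider the natural maps
$$H(X)_{hS^1}[1]\to T(X)_{hS^1}[1]\to F(X).$$
Homotopy orbits commute with colimits, so refinement gives a map $\bH(M)_{hS^1}[1]\to\bF(M).$ Let $\tau$ be the image of $\gamma.$ By Lemma \ref{lem:coefficients} it vanishes in $\bF(M)[1/t],$ so it is killed by a power of $t.$ Its reduction in $\bF(M)/t\simeq\bT(M)$ is the image of $\tau_0.$ Let $\beta$ be the image of $\beta_0$ in $\bT(M^\vee)\simeq\bF(M^\vee)/t.$ The transformations $\bH\to\bT$ and $\bF\to\bT$ are monoidal, hence $\langle\tau,\beta\rangle=1.$

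\medskip\noindent{\bf Claim 2.} {\it For every $r\geq1$ there is a linked pair at $E_r,$ of the same degree $i.$}\medskip

The Frobenius $\varphi:\bF\to\bP$ is monoidal. So it takes a linked pair at $d$ to a linked pair for $\bP$ at $\varphi(d).$ In $\pi_*P(\one),$ the element $\varphi(t)$ is a unit multiple of $E_1,$ and $\varphi(E_{r-1})=E_r.$ By Claim 1 and induction, it suffices to lift a linked pair $(\tau',\beta')$ for $\bP$ at $E_r$ along $\can.$

Choose $m$ with $E_r^m\tau'=0.$ Then $\tau'$ is the boundary of a class in $\pi_{i+1}(\bP(M)/E_r^m).$ By Proposition \ref{prop:can} this class lifts to $\pi_{i+1}(\bF(M)/E_r^m).$ The boundary $\tau$ of the lift is killed by $E_r^m,$ and $\can(\tau)=\tau'.$ The same proposition for $M^\vee$ gives a lift $\beta$ of $\beta'.$ The class $\langle\tau,\beta\rangle$ maps to $1$ under $\can.$ By the same proposition for $U,$ it is equal to $1.$

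\medskip
Finally, take a linked pair $(\tau,\beta)$ at $E_r$ with $r$ large. By Proposition \ref{prop:boundary} the class $\tau$ is divisible by $E_r,$ hence so is $\langle\tau,\beta\rangle=1.$ But by Proposition \ref{prop:can} this pairing takes values in the field $\fS[1/p]/E_r.$ This contradiction shows that the circle action is trivial.
\end{proof}

\subsection{Families}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Let $\mathfrak p$ be the kernel of $A\to L.$ Since $\HH(\cC/A)$ is perfect, there is $a\in A\setminus\mathfrak p$ such that its base change $V$ to $A'=(A/\mathfrak p)[1/a]$ has finite free homotopy groups. The ring $A$ is Jacobson. So the maximal ideals of $A'$ come from maximal ideals of $A,$ and their intersection is zero. Their residue fields are finite extensions of $K,$ so Theorem \ref{th:main} applies to the corresponding fibers of $\cC.$

Consider the homotopy fixed point spectral sequence of $V.$ If all differentials before a given page vanish, then this page consists of finite free $A'$-modules and commutes with base change. Its differentials vanish modulo every maximal ideal, hence they are zero. By induction the spectral sequence degenerates. Thus a basis of $\pi_*V$ lifts to $\pi_*V^{hS^1},$ and the circle action on $V$ is trivial. The same then holds for $V\otimes_{A'}L.$
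\end{proof}

\end{document}
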